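\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,enumitem}
\setlist[enumerate,1]{label={\upshape(\roman*)}}
\numberwithin{equation}{section}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem*{coro}{Corollary}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\mt}{\widetilde M}
\newcommand{\ft}{\widetilde f}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\Fix}{Fix}

\title[Coherent diffeomorphisms homotopic to the identity]{Dynamically coherent partially hyperbolic diffeomorphisms homotopic to the identity on 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
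Among closed $3$-manifolds whose fundamental group is not virtually solvable, we determine those on which every dynamically coherent partially hyperbolic diffeomorphism homotopic to the identity has an iterate that is a discretized Anosov flow. The exceptions are exactly the non-Seifert graph manifolds that carry a transversely orientable skew Anosov flow. No transitivity or minimality is assumed. The model flows can be taken smooth: we also prove that every topological Anosov flow in dimension $3$ is orbit equivalent to a smooth one.
\end{abstract}

\maketitle

\section{Introduction}

A diffeomorphism $f$ of a closed $3$-manifold $M$ is \emph{partially hyperbolic} if $TM$ is a sum of invariant line bundles
\[ TM=E^s\oplus E^c\oplus E^u \]
such that some iterate contracts $E^s$, expands $E^u$, and acts on $E^c$ at a rate strictly between the other two at each point. It is \emph{dynamically coherent} if it preserves foliations $\cW^{cs}$ and $\cW^{cu}$ tangent to $E^s\oplus E^c$ and $E^c\oplus E^u$. These intersect in the \emph{center foliation} $\cW^c$.

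The basic examples homotopic to the identity are the \emph{discretized Anosov flows} $x\mapsto\phi_{r(x)}(x)$, where $\phi$ is an Anosov flow and $r$ is positive and continuous. Pujals' conjecture \cite{BW} proposed that, apart from algebraic models, these account for everything. We determine where this is true for dynamically coherent diffeomorphisms homotopic to the identity.

\subsection{Homotopy, coherence, and smoothness}
Barthelm\'e, Fenley, Frankel and Potrie announced in \cite{BFFP0}, and proved in \cite{BFFP1}, that such a diffeomorphism has an iterate that is a discretized Anosov flow when $M$ is Seifert or hyperbolic. On Seifert manifolds coherence is automatic \cite{BFFP2}. On other manifolds they assumed that $\cW^{cs}$ and $\cW^{cu}$ have no proper closed invariant saturated subsets. They showed that the only alternative is then a \emph{double translation}, where a lift of $f$ translates both leaf spaces \cite[Theorem C]{BFFP1}. They expected an atoroidal piece to rule this out, and left graph manifolds open.

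Since then, Fenley and Potrie \cite{FP} have shown that chain transitive partially hyperbolic diffeomorphisms on manifolds with fundamental group of exponential growth are \emph{collapsed Anosov flows} in the sense of \cite{BFP}. They announce an extension, with Hammerlindl, that needs no recurrence. Bowden and Massoni, with an appendix by Barthelm\'e, Fenley and Potrie, have constructed double translations \cite{BM}. These results do not say which double translations can be dynamically coherent.

A second issue is that the flows in all these classifications are only \emph{topological} Anosov flows. It is conjectured that each of them is orbit equivalent to a smooth one \cite{BW,BFFP0}. Shannon \cite{Sha} proved this for transitive flows, and the general case is listed as open in \cite{BeI}.

\subsection{Results}
Except in Theorem~\ref{thmC}, we assume that $\pi_1(M)$ is not virtually solvable; see \cite{HP} for the solvable case. A \emph{graph manifold} is an orientable irreducible manifold that is not Seifert, but whose JSJ pieces all are. An Anosov flow is \emph{skew} if it is $\RR$-covered and not orbit equivalent to a suspension. It is \emph{oriented} if its weak foliations are transversely orientable. An oriented skew flow has canonical self orbit equivalences homotopic to the identity, the \emph{shifts} $b_N$ of \S\ref{ss.skew}.

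\begin{thmintro}[General manifolds]\label{thmA}
Let $f\colon M\to M$ be a dynamically coherent partially hyperbolic diffeomorphism homotopic to the identity. Then $\cW^c$ is homeomorphic to the orbit foliation of a smooth Anosov flow $\phi$, and either
\begin{enumerate}
\item some iterate of $f$ is topologically conjugate to a discretization of $\phi$; or
\item $M$ is a graph manifold, $\phi$ is an oriented skew flow, and $f^2$ permutes the orbits as a shift $b_N$ with $N\neq0$.
\end{enumerate}
\end{thmintro}

By Mostow rigidity this contains Theorem~B of \cite{BFFP0}, which it extends to every manifold with a hyperbolic piece. One would like to eliminate case (ii) as well. This cannot be done.

\begin{thmintro}[Graph manifolds]\label{thmB}
Every graph manifold carrying an oriented skew flow admits a dynamically coherent partially hyperbolic diffeomorphism $f$ homotopic to the identity, such that no iterate of $f$, or of a lift of $f$ to a finite cover, is topologically conjugate to a discretized Anosov flow.
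\end{thmintro}

The Handel--Thurston flows \cite{HT,Bar96} show that such manifolds exist. The two theorems give the exact range of the classification.

\begin{coro}
Every dynamically coherent partially hyperbolic diffeomorphism of $M$ homotopic to the identity has an iterate conjugate to a discretized smooth Anosov flow if and only if $M$ is not a graph manifold carrying an oriented skew flow.
\end{coro}

The flow in Theorem~\ref{thmA} need not be transitive. Its smoothness comes from the following result, which settles the conjecture above.

\begin{thmintro}[Smooth models]\label{thmC}
Every topological Anosov flow on a closed $3$-manifold is orbit equivalent to a $C^\infty$ Anosov flow.
\end{thmintro}

We set up notation in \S2. Theorem~\ref{thmA} is proved in \S3--4 and Theorem~\ref{thmB} in \S5. Theorem~\ref{thmC} is proved in \S6, which uses only \S\ref{ss.anosov}. The limits of the arguments are discussed in \S7.

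\section{General outline}

Write $\Gamma=\pi_1(M)$. Foliations and flows keep their names when lifted to the universal cover $\mt$. A map homotopic to the identity has a \emph{good lift} $\ft$, which commutes with $\Gamma$ and hence moves points a bounded distance. The duration of an orbit segment $\sigma$ is denoted $|\sigma|$.

\subsection{Anosov flows}\label{ss.anosov}
A \emph{topological Anosov flow} is a continuous nonsingular flow $\phi$ preserving two topologically transverse $2$-dimensional foliations $\cF^s,\cF^u$. Orbits in a leaf of $\cF^s$ are asymptotic in the future and separate in the past, and symmetrically for $\cF^u$. We use the following standard facts in $\mt$ (see \cite{BaM}).
\begin{enumerate}[label=(A\arabic*)]
\item $\mt$ is a principal $\RR$-bundle over the orbit space $\cO\cong\RR^2$. In particular, points of an orbit that are close in $\mt$ are close in time. A stable and an unstable leaf share at most one orbit.
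\item There is $\eps_0>0$ such that, for each $\eps>0$ and all large $T$, an orbit passing within $\eps_0$ of every point of $\phi_{[-T,T]}(x)$ passes within $\eps$ of $x$.
\item The forward orbits of two points in a stable leaf are asymptotic, uniformly over compact sets of pairs. The same holds for backward orbits in unstable leaves.
\end{enumerate}

\begin{lema}\label{l.dense}
A closed $\cF^s$-saturated set $Z\subset M$ that meets every minimal set of $\cF^u$ equals $M$. The same holds with $s$ and $u$ exchanged.
\end{lema}
\begin{proof}
Each unstable leaf accumulates on a minimal set, so it meets $Z$ by transversality. By compactness, each point $\phi_r(x)$ is joined to $Z$ by a path of bounded size in its unstable leaf. Flowing back and letting $r\to\infty$, (A3) gives $x\in Z$.
\end{proof}

\subsection{Skew flows}\label{ss.skew}
Let $\phi$ be a smooth oriented skew flow. By \cite{Bar95,Fen94}, both leaf spaces can be identified with $\RR$ so that the following hold.
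\begin{enumerate}[label=(S\arabic*)]
\item $\Gamma$ acts on both by the same increasing homeomorphisms, which commute with $\xi\mapsto\xi+1$, and $\cO=\{(u,s):u<s<u+1\}$.
\item Point stabilizers are trivial or cyclic, and the points with nontrivial stabilizer are dense. An element $\gamma\ne1$ has fixed points exactly when its translation number $\rot(\gamma)$ vanishes. It then has two fixed points modulo $1$, one attracting and one repelling.
\end{enumerate}
It follows that an increasing homeomorphism commuting with such a $\gamma$ acts on $\Fix(\gamma)$ as an integer translation.

Choose an adapted metric. Let $u(x)$ and $s(x)$ be the leaves through $x\in\mt$. Let $I_r(x)\subset\RR$ be the closed interval of stable leaves meeting the strong unstable arc $W^{uu}_r(x)$ of radius $r$, and put $t(x)=\max I_1(x)$. Along an orbit, $t$ decreases strictly from $u+1$ to $s$. So $(u,s,t)$ identifies $\mt$ equivariantly with the space of triples (compare \cite{Thu})
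\[ \Theta=\{(u,s,t):u<s<t<u+1\}. \]
For $N\in\ZZ$ the \emph{shift} is
\[ b_N(u,s,t)=(u+N,s+N,t+N). \]
It commutes with $\Gamma$ and maps oriented orbits to oriented orbits.

\subsection{Strategy}
We first reduce to the case where $\ft$ is a shift $b$ followed by a bounded slide along the orbits. Coherence then amounts to a race: the $\ft$-orbit of a point must overtake the $b$-orbit of every point ahead of it on its flow line. This is impossible if $b$ stretches flow lines exponentially, as it does when there is a hyperbolic piece. In a graph manifold, $b$ adds only a bounded length to each passage through a piece, and a long enough slide wins the race.

\section{A key general proposition}

In \S3--4, $f$ is as in Theorem~\ref{thmA}. We replace it by $f^2$, so that $\ft$ preserves the orientations of the three bundles on $\mt$.

\begin{prop}\label{p.key}
The center foliation is the orbit foliation of a topological Anosov flow with weak stable and unstable foliations $\cW^{cs}$ and $\cW^{cu}$. Either $\ft$ fixes every orbit and no point, or the flow is an oriented skew flow and $\ft$ acts on $\cO$ as $b_N$ with $N\ne0$.
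\end{prop}

For chain transitive $f$ this can be deduced from \cite{FP} and \cite{BG}. The lemmas below take the place of recurrence. Until the end of the proof we work in a finite cover where the bundles are oriented. Each lemma holds equally for $\cW^{cu}$. The foliations have no compact leaves \cite{HHU}, so a lifted leaf is a properly embedded plane that meets each transversal at most once.

\subsection{Gromov hyperbolic leaves}
The next lemma is in the spirit of \cite{FPerg}.

\begin{lema}\label{l.nomeasure}
The foliation $\cW^{cs}$ has no transverse invariant measure.
\end{lema}
\begin{proof}
Such a measure has no atoms, as no leaf is compact, and it gives positive mass to some closed transversal $\alpha$. The signed mass of a loop depends only on its free homotopy class. Homotope $\alpha$ to a concatenation of paths in leaves and finitely many unstable arcs. Then $f^{-n}\alpha$ is homotopic to $\alpha$, but its mass tends to $0$.
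\end{proof}

By Candel's theorem \cite{Can}, we may therefore give the leaves a continuous family of hyperbolic metrics. A nontrivial deck transformation fixing a leaf acts on it as a hyperbolic isometry.

\subsection{Fixed leaves}
Let $\Lambda^{cs}$ be the union of the leaves of $\cW^{cs}$ whose lifts are fixed by $\ft$. By \cite[\S3]{BFFP1} it is closed. Moreover, each component $V$ of the complement of its lift has leaf space $\RR$, on which $\ft$ acts as a translation.

\begin{lema}\label{l.minfixed}
If $\Lambda^{cs}\neq\emptyset$, then it contains every minimal set of $\cW^{cs}$.
\end{lema}
\begin{proof}
A boundary leaf of $V$ projects to a noncompact leaf, which accumulates on itself. So there are arbitrarily short transversals with interior in $V$ and both ends on $\partial V$. As $\ft$ fixes the boundary leaves and translates those of $V$, these transversals cross every leaf of $V$. Hence the closure of every leaf meets $\Lambda^{cs}$.
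\end{proof}

The following lemma localizes the argument of \cite[\S4]{BFFP1} to a minimal set.

\begin{lema}\label{l.closedcenter}
Let $Y\subset\Lambda^{cs}$ be a minimal set. Then $\ft$ has no periodic point above $Y$, and $Y$ contains a closed center leaf.
\end{lema}
\begin{proof}
No leaf of $Y$ is isolated. So the unstable leaf of a periodic point would cross other fixed leaves, each at a single point, which would then be periodic. This contradicts expansion.

Above $Y$, the leafwise distance from $x$ to $\ft x$ is finite, $\Gamma$-invariant and upper semicontinuous, hence bounded. An essential lamination by planes exists only in the $3$-torus \cite{Li}, so some lifted leaf $L$ of $Y$ is fixed by an element $\gamma\neq1$.

There are no closed stable leaves, so $\gamma$ acts freely on the space of stable leaves of $L$. Its \emph{axis} is the set of leaves $S$ separating $\gamma^{-1}S$ from $\gamma S$, and is $\ft$-invariant. By \cite{Bar98}, the axis is the same for all nontrivial powers of $\gamma$. It is either a line, or a $\ZZ$-indexed union of disjoint closed intervals whose adjacent endpoints are non-separated.

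\emph{Suppose that the axis is a line $\ell$.} Choose a continuous $\gamma$-equivariant map $\omega\colon\ell\to L$ selecting a point on each leaf. By stable contraction, $\ft^n\omega\ft^{-n}$ converges uniformly to an equivariant map $\omega_\infty$. Take finitely many center arcs whose stable leaves cover $\ell/\gamma$. Their $\ft^n$-images still cover $\ell/\gamma$, and they approach $\omega_\infty$ uniformly along stable leaves. So for every $n$, a short arc of $\omega_\infty$ splits into boundedly many pieces, each within $o(1)$ of a center plaque. The arc therefore lies in one plaque, and $\omega_\infty$ is a $\gamma$-invariant center leaf.

\emph{Suppose that the axis is not a line.} We derive a contradiction. No center arc joins a stable leaf to its image under a nontrivial power of $\gamma$, since this would produce a line axis. Consequently all stable and center rays are proper in $L/\gamma$.

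Both $\gamma$ and $\ft$ shift the intervals of the axis. So some $g=\gamma^{-k}\ft^m$ with $m>0$ fixes two non-separated leaves $S,S'$ of the axis. It has fixed points $x\in S$ and $x'\in S'$, and so $k\ne0$. The center leaves $c\ni x$ and $c'\ni x'$ are $g$-invariant. They are distinct, since a transversal cannot meet both $S$ and $S'$.

Choose $y\in c$ near $x$ whose stable leaf meets $c'$ at a point $y'$. Then $d(g^jy,g^jy')\to0$. If the monotone sequence $g^jy$ converged in $c$, its limit would also lie in $c'$. Thus $g^jy$ goes to infinity along a ray of $c$. Beyond $y$ this ray has no fixed point, so it crosses no $g$-fixed stable leaf. It therefore stays between $\gamma^{-k}S=\ft^{-m}S$ and $\gamma^kS=\ft^mS$, and so within bounded distance of $S$.

Let $q\colon L\to\RR$ be the nearest point projection to the geodesic axis of $\gamma$, scaled so that $q\circ\gamma^{-k}=q+2$. Far from this geodesic $\ft^m$ changes $q$ by less than $1$, so $q\circ g>q+1$ there. By properness, $q(g^jy)\to+\infty$. On the other hand, both ends of $S$ are swept out by the negative iterates of a compact set, so $q$ is bounded above on $S$. Since $q$ is Lipschitz, this is a contradiction.
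\end{proof}

\subsection{Bubble leaves}
A leaf is a \emph{bubble leaf} if, in its lift, all rays of all center leaves converge to one ideal point. Such a leaf contains no closed center leaf.

\begin{lema}\label{l.bubble}
If a minimal set $Y$ of $\cW^{cs}$ consists of bubble leaves, then $Y=M$.
\end{lema}
\begin{proof}
By Lemmas~\ref{l.minfixed} and~\ref{l.closedcenter}, $\Lambda^{cs}$ is empty. So $\cW^{cs}$ is $\RR$-covered without compact leaves. Its minimal set is then unique, hence $f$-invariant.

Suppose $Y\ne M$. The set $A$ of points whose unstable leaf misses $Y$ is compact and invariant. It is nonempty, because it contains the $\omega$-limit set of every point outside $Y$. It meets finitely many components of $M\smallsetminus Y$, so one of these, say $V/G$ with $V\subset\mt$, is periodic.

The region $V$ lies between two leaves. The group $G$ preserves each of them and fixes its distinguished ideal point, so $G$ is trivial or cyclic. Some lift $g$ of a positive iterate of $f$ therefore preserves $V$ and commutes with $G$.

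Let $K$ be a compact fundamental set for $G$ on the part of $V$ above $A$. The $g^n$-image of an unstable arc in that part is covered by $O(n)$ translates of $K$. Each translate contains a bounded length of it, since an unstable leaf passes at most once through each foliation box of $\mt$. This contradicts exponential growth.
\end{proof}

\subsection{Proof of Proposition~\ref{p.key}}
In the oriented case, a \emph{generalized Reeb surface} is an annular region of a leaf, saturated by center leaves, whose boundary leaves lift to pairwise non-separated leaves. Its boundary consists either of two closed leaves, or of one closed leaf and some noncompact ones. The following theorem is stated in \cite{FP} for any pair of transverse Reebless foliations, with their intersection in the role of $\cW^c$.

\begin{teo}[{\cite[Theorem B]{FP}}]\label{t.FP}
If $\cW^{cs}$ and $\cW^{cu}$ have Gromov hyperbolic leaves, then one of the following holds:
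\begin{enumerate}
\item some leaf contains a generalized Reeb surface;
\item each foliation has a nonempty closed sublamination of bubble leaves;
\item lifted center leaves are uniform quasigeodesics in the leaves of both foliations.
\end{enumerate}
If both foliations are minimal, then {\upshape(ii)} occurs only when they are weak stable foliations of a suspension Anosov flow.\footnote{The wording of this addendum in \cite{FP} refers to the ``last option''. It is the bubble option that is meant, as the deduction of Theorem~A there requires.}
\end{teo}

Option (ii) is excluded by Lemma~\ref{l.bubble}, since $\Gamma$ is not virtually solvable.

In option (i), say in a leaf of $\cW^{cs}$, orient $E^s$ to point inward along the boundary. This is possible because the boundary leaves are non-separated. If the surface is compact, it traps the stable flow. Otherwise, a center leaf near the noncompact boundary returns to a short stable arc issuing from that boundary. Closing it up along this arc gives a curve which, together with the closed boundary leaf, bounds a compact trapping annulus. In both cases the Poincar\'e--Bendixson theorem gives a closed stable leaf, which is impossible.

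So (iii) holds. By \cite[Theorems B and D]{BFP}, under our orientability assumptions there is then a topological Anosov flow whose orbit space is equivariantly homeomorphic to the center leaf space, with its weak foliations corresponding to $\cW^{cs}$ and $\cW^{cu}$. As $\cW^c$ is a true foliation, the usual averaging argument \cite{Bar95} promotes this to a homeomorphism taking orbits to center leaves. We direct the flow so that $\cW^{cs}$ is its weak stable foliation.

Suppose that $\Lambda^{cs}$ and $\Lambda^{cu}$ are both nonempty. By Lemmas~\ref{l.minfixed} and~\ref{l.closedcenter}, each minimal set of $\cW^{cs}$ contains a closed orbit in a fixed leaf. A lift of this orbit is the only orbit in its stable leaf that is invariant under its stabilizer, so $\ft$ fixes it. Thus $\Lambda^{cu}$ meets every minimal set of $\cW^{cs}$, and $\Lambda^{cu}=M$ by Lemma~\ref{l.dense}. Symmetrically $\Lambda^{cs}=M$, so $\ft$ fixes every orbit. It fixes no point, since the first paragraph of the proof of Lemma~\ref{l.closedcenter} now applies to every leaf.

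Otherwise $\ft$ translates one of the leaf spaces, which is $\RR$. The flow is then skew, and we may take it smooth by Theorem~\ref{thmC}. By (S2), $\ft(s)-s\in\ZZ$ for a dense set of leaves $s$. So $\ft$ acts as $b_N$ on $\cO$, with $N\neq0$.

Finally, we return to the original manifold. Every deck transformation preserves the direction in which the center leaves of a leaf of $\cW^{cs}$ are asymptotic, so the flow descends. In the skew case, deck transformations commute with $\ft$ and so preserve the orientations of the leaf spaces. The flow is therefore oriented. \qed

\section{Manifolds with a hyperbolic piece}

Assume the second alternative of Proposition~\ref{p.key}. After a conjugacy, $\phi$ is smooth and
\[ \ft(x)=\phi_{r(x)}(b(x)), \]
where $b=b_N$ and $r$ is $\Gamma$-invariant and continuous, hence bounded. Lengths of unstable arcs of $f$ are measured before the conjugacy.

\subsection{Coherence forces slow growth}

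\begin{prop}\label{p.slow}
For every orbit segment $\sigma$, the duration $|b^m\sigma|$ grows subexponentially as $m\to+\infty$.
\end{prop}
\begin{proof}
By compactness there is $T\geq\sup|r|$ such that, for every $x$, the positive unit unstable arc of $f$ at $x$ crosses the leaf $t(\phi_Tx)$. Put
\[ G(m)=\sup\{|b^m\sigma|:|\sigma|\le T\}. \]

Fix $L>0$. Given $x$, choose $y$ on its positive unstable ray with $s(x)<s(y)<t(\phi_Lx)$. For large $n$ the unstable arc from $\ft^nx$ to $\ft^ny$ has length more than $1$, so
\[ t(\phi_T\ft^nx)<s(y)+nN<t(b^n\phi_Lx). \]
Thus $\phi_T\ft^nx$ is ahead of $b^n\phi_Lx$ on their common orbit. By compactness, one value $n=n(L)\ge1$ works for all $x$.

Let $\sigma_k$ be the segment between $b\ft^{k-1}x$ and $\ft^kx$, so that $|\sigma_k|\le T$. The segments $b^{n-k}\sigma_k$ for $1\le k\le n$, followed by $\phi_{[0,T]}(\ft^nx)$, form a chain from $b^nx$ to $\phi_T\ft^nx$. So they cover $b^n\phi_{[0,L]}(x)$. Applying $b^{m-n}$ and taking $L=G(j)$, we get
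\[ G(m+j)\le 2\sum_{k=1}^{n}G(m-k)\qquad\text{for all } m\ge n=n(G(j)). \]
Given $\mu>1$, choose $j$ with $\mu^j\ge2/(\mu-1)$. Induction on $m$ then gives $G(m)\le C\mu^m$.
\end{proof}

\subsection{A hyperbolic piece forces fast growth}
For hyperbolic manifolds the next result is due to Barthelm\'e and Fenley \cite{BF}.

\begin{prop}\label{p.fast}
If $M$ is hyperbolic or has a hyperbolic JSJ piece, then $|b^m\sigma|$ grows exponentially for some orbit segment $\sigma$.
\end{prop}
\begin{proof}
The group $\Gamma$ is non-elementary and hyperbolic relative to the groups of its maximal graph submanifolds and remaining JSJ tori \cite{Dah,AFW}.

We first find a loxodromic element $\gamma$ with a fixed point in $\RR$. Take $\gamma_1\neq1$ with an attracting fixed point $p\in\RR$. If $\gamma_1$ is parabolic, let $\gamma_2$ be a conjugate with a different parabolic point. By ping-pong, $\gamma_1^k\gamma_2^{\pm k}$ is loxodromic for large $k$. By (S2), $\gamma_2$ does not fix $p$, and one of its two fixed points adjacent to $p$ lies in the $\gamma_1$-basin of $p$. For the corresponding sign, $\gamma_1^k\gamma_2^{\pm k}$ maps a small interval around $p$ into itself, as required.

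By Gerasimov's theorem \cite{Ger}, the Floyd completion of $\Gamma$ for some exponential weight maps continuously onto the Bowditch compactification. The two fixed points of $\gamma$ in the latter are distinct. Hence, for a base point $x_0$, there are $\lambda\in(0,1)$ and $c_0>0$ such that every $\gamma$-invariant curve $c\subset\mt$ satisfies
\[ \int_c\lambda^{d(x_0,x)}\,dx\ge c_0 . \]

Let $\sigma$ be a fundamental segment of a $\gamma$-invariant orbit, and put $\ell_m=|b^m\sigma|$. Apply the inequality to $c_m=\bigcup_k\gamma^kb^m\sigma$. The function $s$ is coarsely Lipschitz, so $c_m$ stays at distance at least $am-C$ from $x_0$, for some $a>0$. Also $b^m\sigma$ lies within $C(m+\ell_m)$ of $x_0$, and $d(x_0,\gamma^kx_0)$ grows linearly in $|k|$. Summing over $k$ gives
\[ c_0\le C'\ell_m(m+\ell_m)\lambda^{am}, \]
so $\ell_m$ grows exponentially.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
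By Theorem~\ref{thmC}, the flow of Proposition~\ref{p.key} has a smooth model. In the first alternative of that proposition, $\ft(x)=\phi_{r(x)}(x)$ with $r$ continuous, $\Gamma$-invariant and nowhere zero. Reversing time if necessary gives (i).

In the second alternative, Propositions~\ref{p.slow} and~\ref{p.fast} and geometrization show that $M$ is Seifert or a graph manifold. If $M$ is a graph manifold we are in case (ii). If $M$ is Seifert, (i) holds by \cite[Theorem A]{BFFP1}.
\end{proof}

\section{Graph manifolds}

Let $\phi$ be a smooth oriented skew flow on a graph manifold $M$. We call the lifts to $\mt$ of the JSJ pieces and tori \emph{pieces} and \emph{walls}. Their dual graph is a tree. Lemmas~\ref{l.Z2}--\ref{l.additive} reflect Barbot's description of these flows \cite{Bar96}; we prove what is needed directly.

\subsection{The shift on a Seifert piece}

\begin{lema}\label{l.Z2}
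Every subgroup $\ZZ^2$ of $\Gamma$ contains a nontrivial element with fixed points in $\RR$, and an element whose translation number is a nonzero integer.
\end{lema}
\begin{proof}
On $\ZZ^2$, $\rot$ is a homomorphism. Suppose it is injective. Then $\ZZ^2$ preserves a non-atomic $1$-periodic measure on $\RR$, and infinitely many of its elements satisfy $|\rot|\le1$. Take a triple that cuts $[u,u+1]$ into three arcs of positive measure. Those elements keep it in a compact subset of $\Theta$, contradicting proper discontinuity.

So $\rot(\gamma)=0$ for some $\gamma\ne1$. The group acts on $\Fix(\gamma)$ by integer translations. These are not all trivial, because stabilizers are cyclic.
\end{proof}

\begin{lema}\label{l.fiber}
There is $N\geq1$ such that each piece $P$ admits a cocompact subgroup $G<\Gamma$ and an element $h\in\Gamma$ centralizing $G$ with $\rot(h)=N$.
\end{lema}
\begin{proof}
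A finite index subgroup $G$ of the stabilizer of $P$ has a central element $h\ne1$, given by the fiber. Since $G$ contains a $\ZZ^2$, the element $h$ commutes with an element having fixed points, so $\rot(h)\in\ZZ$.

If $\rot(h)=0$, then $G$ acts on the discrete set $\Fix(h)$ with cyclic kernel and cyclic image, so $G$ is virtually $\ZZ^2$. In that case replace $G$ by $\ZZ^2$ and choose $h$ by Lemma~\ref{l.Z2}. There are finitely many pieces modulo $\Gamma$, so taking powers gives a common value $N$.
\end{proof}

Fix this $N$ and let $b=b_N$.

\begin{lema}\label{l.additive}
For each $R$ there is $C$ such that $|b\sigma|\le|\sigma|+C$ for every orbit segment $\sigma$ lying within distance $R$ of a single piece.
\end{lema}
\begin{proof}
Let $X$ be the closed $R$-neighborhood of a piece. With $G$ and $h$ as above, put $a=h^{-1}b$. This map commutes with $G$, and $|a\sigma|=|b\sigma|$.

We claim that $a$ fixes every orbit contained in $X$. For $x$ on such an orbit, choose $r_n\to\infty$ and $\gamma_n\in G$ such that $\gamma_n^{-1}\phi_{r_n}x$ converges. For $n$ large and $m\gg n$, the element $\gamma_m\gamma_n^{-1}$ maps $I_1(\phi_{r_n}x)$ into $I_2(\phi_{r_m}x)$. The latter is an arbitrarily small neighborhood of $s(x)$ inside the former. So $s(x)$ is a limit of fixed points of nontrivial elements of $G$. On these points $h$ is the translation by $N$, and hence $a$ fixes $s(x)$. Using negative times, it also fixes $u(x)$.

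By cocompactness, $a$ slides the points of the union $X_\infty$ of these orbits by a bounded time. Fix a small $\eps>0$. By cocompactness again, removing bounded initial and final portions of $\sigma$ leaves a segment $[x,y]$ whose ends are as close to $X_\infty$ as we like. Then $ax$ and $ay$ are within $\eps$ of points $x'$ and $y'$ on the orbit of $\sigma$, at bounded time from $x$ and $y$ respectively.

The segments $[x',y']$ and $[ax,ay]$ have $\eps$-close ends, so their durations differ by at most $1$. Indeed, both can be compared with the unique orbit lying in the stable leaf of the first and the unstable leaf of the second, along strong stable and strong unstable leaves respectively. The removed portions have images of bounded duration, and the lemma follows.
\end{proof}

\subsection{The shift does not drift across walls}

\begin{lema}\label{l.walls}
There is $R$ such that every $z\in\mt$ is the final point of a nondegenerate orbit segment $\sigma$ for which each $b^n\sigma$ lies within distance $R$ of a single piece.
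\end{lema}
\begin{proof}
Let $W$ be a wall with stabilizer $Z\cong\ZZ^2$, and let $\gamma\in Z\smallsetminus\{1\}$ have fixed points. These cut $\RR/\ZZ$ into two open arcs $A^\pm$. Let $H^\pm_W\subset\Theta$ be the set of triples with at least two coordinates in $A^\pm$ modulo $1$. Let $\Omega_W$ be the complement of these two disjoint open sets. All three sets are invariant under $Z$ and under $b$.

The group $Z$ acts cocompactly on $\Omega_W$. To see this, note that a triple in $\Omega_W$ has a coordinate fixed by $\gamma$, and at most one coordinate in each arc. An element of nonzero translation number moves it into a bounded part of $\RR^3$. Among the coordinates in $A^\pm$, take the one that is nearest to the fixed coordinate, counting in fundamental domains of $\gamma$. A power of $\gamma$ moves it into a chosen fundamental domain. The three coordinates are then uniformly separated modulo $1$.

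Neither of $H^\pm_W$ is relatively compact modulo $Z$, as one sees from triples shrinking to a point of $A^\pm$. The manifold $\mt/Z$ has exactly two ends, separated by $W/Z$. Hence there is $R$, independent of $W$, with the following properties. The set $\Omega_W$ lies within $R$ of $W$. The points farther than $R$ from $W$ belong to $H^+_W$ on one side of $W$, and to $H^-_W$ on the other.

In particular the family $\{\Omega_W\}$ is locally finite. Along an orbit only $t$ varies, and it is monotone. So a short enough segment $\sigma$ ending at $z$ meets at most one of $H^\pm_W$, for every $W$. The same is then true of $\sigma'=b^n\sigma$.

Call a side of a wall \emph{occupied} if it contains a point of $\sigma'$ farther than $R$ from that wall. The two sides of a wall are never both occupied. It follows that any two occupied sides have a piece in common. Each of them meets the finite subtree spanned by $\sigma'$, so Helly's theorem for trees gives a piece $P$ lying in all occupied sides. For each wall bounding $P$, the side away from $P$ is unoccupied. Thus $\sigma'$ lies within $R$ of $P$.
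\end{proof}

\begin{prop}\label{p.race}
There is $T_0$ such that every sequence $y_{n+1}=\phi_{r_n}(b(y_n))$ with all $r_n\ge T_0$ satisfies $t(y_n)-s(y_n)\to0$.
\end{prop}
\begin{proof}
Take $R$ from Lemma~\ref{l.walls} and $C$ from Lemma~\ref{l.additive}, and put $T_0=C+1$. The points $z_n=b^{-n}y_n$ move forward along a single orbit.

Suppose they converge to a point $z$. For large $n$, the segment $[y_n,b^nz]$ lies within $R$ of a single piece. Its duration $D_n$ then satisfies
\[ D_{n+1}\le D_n+C-r_n\le D_n-1, \]
which is absurd. So $z_n$ goes to the forward end of its orbit, and $t(y_n)-s(y_n)=t(z_n)-s(z_n)\to0$.
\end{proof}

After increasing $T_0$, the proposition also holds for any map that differs from $b$ by a bounded slide along the orbits.

\subsection{The examples}
We use the following result. Its first assertion is \cite[Corollary 8]{BM} together with the paragraph after it, and its second is \cite[Proposition 2.4]{BGHP}.

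\begin{teo}\label{t.BM}
Let $\beta$ be a self orbit equivalence of a smooth oriented Anosov flow $\phi$. There are diffeomorphisms $g$ arbitrarily $C^0$-close to $\beta$ such that $Dg(E^{uu})$ is transverse to $\cF^s$ and $Dg^{-1}(E^{ss})$ is transverse to $\cF^u$. For such $g$, the map $g\circ\phi_T$ is partially hyperbolic for all large $T$.
\end{teo}

Here $E^{ss}$ and $E^{uu}$ are the strong bundles of $\phi$. We take for $\beta$ the map induced by $b$, and choose constants in the following order.

First fix $\eta>0$, small compared with the local product structure of $\phi$ and the modulus of continuity of $b$. Next choose $\delta<\eta$ such that $d(x',bx)\le\delta$ implies $I_\delta(x')-N\subset I_\eta(x)$. Take $g$ with a lift within $\delta$ of $b$, and a thin cone field $\mathcal C$ around $E^{uu}$ such that $Dg(\mathcal C)$ is transverse to $\cF^s$. Finally let $T$ be large, and put
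\[ f=g\circ\phi_T. \]
Then $f$ is partially hyperbolic and homotopic to the identity. Since $D\phi_TDg(\mathcal C)\subset\mathcal C$, its unstable bundle lies in $Dg(\mathcal C)$. For large $T$ we also have
\begin{equation}\label{e.nested}
I_\delta(\ft x)-N\subset I_\eta(\phi_Tx)\subset I_\delta(x).
\end{equation}
So the compact intervals $J_n(x)=I_\delta(\ft^nx)-nN$ are nested.

\begin{lema}\label{l.point}
For every $x\in\mt$, the intersection $\bigcap_{n\ge0}J_n(x)$ is a single point $p(x)$.
\end{lema}
\begin{proof}
Write the intersection as $[s_0,s_1]$, and put $x_n=\ft^nx$. Let $w_n\in W^{uu}_\delta(x_n)$ be the point on the leaf $s_0+nN$. By \eqref{e.nested}, $\phi_Tw_n\in W^{uu}_\eta(\phi_Tx_n)$. So $b\phi_Tw_n$ is close to $w_{n+1}$ and lies in the same weak stable leaf.

We define points $y_n$ in a fixed small strong stable neighborhood of $w_n$, starting with $y_0=w_0$. Given $y_n$, contraction by $\phi_T$ shows that $b\phi_Ty_n$ is also close to $w_{n+1}$ in that weak stable leaf. Within time $1$ its orbit crosses the strong stable neighborhood of $w_{n+1}$, and we let $y_{n+1}$ be the crossing point.

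Then $y_{n+1}=\phi_{r_n}(by_n)$, and $r_n\ge T_0$ if $T$ is large. Since $y_n$ is close to $x_n$, we have $I_\delta(x_n)\subset I_1(y_n)$. Hence $s_1-s_0\le t(y_n)-s(y_n)$, which tends to $0$ by Proposition~\ref{p.race}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
By Dini's theorem, the functions $p_n=s\circ\ft^n-nN$ converge locally uniformly to $p$. So $p$ is continuous and $\Gamma$-equivariant, and $p\circ\ft=p+N$.

Each $p_n$ is monotone along the strong unstable leaves of $f$, and hence so is $p$. Suppose that $p$ is constant on an unstable arc $\alpha$. By \eqref{e.nested}, one weak stable leaf meets $W^{uu}_\eta(y)$ for every $y\in\phi_T\ft^n\alpha$. This is impossible for large $n$, because that curve is long and tangent to $\mathcal C$. Thus $p$ is strictly monotone along unstable leaves.

The level sets of $p_n$ are the leaves of $f^{-n}\cF^s$. As $\cF^s$ is transverse to $E^u$, their tangent planes converge uniformly to $E^s\oplus E^c$. So their plaques through a point $x$ subconverge to a $C^1$ disc tangent to $E^s\oplus E^c$, on which $p$ is constant. By strict monotonicity, this disc is the whole level set of $p$ near $x$. The level sets of $p$ therefore define an $f$-invariant foliation tangent to $E^s\oplus E^c$.

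The map $f^{-1}$ is smoothly conjugate to $g^{-1}\circ\phi_{-T}$. The reversed flow is again an oriented skew flow, and $b^{-1}$ differs from one of its shifts by a bounded slide. Choosing the constants to suit both flows, we obtain a center unstable foliation in the same way. So $f$ is dynamically coherent.

Suppose now that $f^k(x)=\psi_{r(x)}(x)$, where $r>0$ and $\psi$ is conjugate to a topological Anosov flow. Since $M$ is not Seifert, $\Gamma$ has trivial center. The good lift of $f^k$ is thus unique, and $\ft^k$ moves points forward along the orbits of $\psi$.

Let $\gamma$ translate a lifted closed orbit of $\psi$ forward, and let $x$ lie on that orbit. Then $\ft^{kn}x=\gamma^{m_n}z_n$, with $m_n\to+\infty$ and $z_n$ bounded. Since $p(\ft^{kn}x)=p(x)+knN$, we get $\rot(\gamma)>0$.

But $\psi$ is not a suspension, so it has two closed orbits of which one is freely homotopic, up to positive powers, to the inverse of the other \cite{Bar95,Fen94,Fen98}. Their translation numbers have opposite signs, a contradiction. The same argument applies in finite covers, where any lift of $f$ has an iterate induced by a power of $\ft$.
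\end{proof}

\section{Smooth models}

Let $\phi$ be any topological Anosov flow. We put measures on the transversals to $\cF^s$ and $\cF^u$ for which holonomy is $C^1$ and hyperbolic. The idea of obtaining smooth structures from prescribed Radon--Nikodym derivatives is due to Cawley \cite{Caw} and, for transitive flows, Asaoka \cite{Asa}; see also \cite{Pot}. To handle the non-transitive case, we tune the derivative separately near each attractor and make it large on the orbits that avoid their basins.

\subsection{Cocycles}
Call a continuous function $w\colon M\to[0,\infty)$ \emph{admissible} if, for $x,y$ in a common stable leaf of $\mt$, the limit
\[ B_w(x,y)=\lim\Big(\int_0^rw(\phi_\xi x)\,d\xi-\int_0^{r'}w(\phi_\xi y)\,d\xi\Big) \]
exists locally uniformly in $(x,y)$. Here $r,r'\to\infty$ with $d(\phi_rx,\phi_{r'}y)\to0$. Then $B_w$ is continuous and $\Gamma$-invariant, and
\[ B_w(x,y)+B_w(y,z)=B_w(x,z),\qquad B_w(x,\phi_rx)=\int_0^rw(\phi_\xi x)\,d\xi. \]

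\begin{lema}\label{l.admissible}
For each $x_0\in M$ there are admissible functions that are positive at $x_0$ and have arbitrarily small support.
\end{lema}
\begin{proof}
Take a small flow box $D\times[-\kappa,\kappa]$ centered at $x_0$. On it put $w(z,\xi)=\rho(z)\chi(\xi)$, where $\chi$ is a bump function of integral $1$ and $\rho$ is supported in the interior of the disc $D$. An orbit crossing the box at $z$ contributes $\rho(z)$ to the integral. We choose $\rho$ using Frink's lemma, as in \cite{Fat}.

By (A1), we can choose $\eps\le\eps_0/3$ so that an orbit following a segment of duration $r$ within distance $\eps$ takes a time between $0.9r-1$ and $1.1r+1$ to do so. Put $T_k=(3/2)^k$ and lift $D$ to $\mt$. Let $U_k$ be the set of pairs $(z,z')\in D\times D$ such that the orbit of each point passes within $\eps$ of every point of the other's orbit over $[-T_k,T_k]$. By (A2), the $U_k$ form a basis of neighborhoods of the diagonal.

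For large $k$ we have $U_{k+1}\circ U_{k+1}\circ U_{k+1}\subset U_k$. Indeed, the three steps give $3\eps$-closeness over a time range at least $T_{k+1}/1.21-O(1)$. This exceeds $T_k$ by an arbitrarily large amount, so (A2) restores $\eps$-closeness over $[-T_k,T_k]$.

Frink's lemma \cite[Lemma 6.12]{Kel} now gives a compatible metric on $D$ that is $O(2^{-k})$ on $U_k$. Take $\rho\geq0$ Lipschitz for this metric and positive at $x_0$. Let $(x,y)$ range over a compact set of pairs in common stable leaves. By (A3), corresponding crossings of their orbits after time $2T_k+O(1)$ form pairs in $U_k$. There are $O(T_k)$ crossings between two consecutive such times, and $\sum_k T_k2^{-k}<\infty$.
\end{proof}

\subsection{Transverse measures}
A \emph{transversal} is an arc in $\mt$ topologically transverse to $\cF^s$.

\begin{prop}\label{p.measure}
There are an admissible function $w>0$ and a $\Gamma$-invariant family of Radon measures $\mu_\tau$ on the open transversals, non-atomic and of full support, such that every holonomy map $h\colon\tau\to\tau'$ satisfies
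\begin{equation}\label{e.RN}
\frac{d\,h^*\mu_{\tau'}}{d\mu_\tau}(x)=e^{B_w(x,hx)} .
\end{equation}
\end{prop}
\begin{proof}
\emph{Step 1: attractors.} For a minimal set $A$ of $\cF^u$, the union of the stable leaves meeting $A$ is open and contains a neighborhood of $A$ of uniform size. Its points converge to $A$ under the flow, so these \emph{basins} are pairwise disjoint. There are thus finitely many minimal sets $A_1,\dots,A_m$, with basins $V_1,\dots,V_m$.

By Lemma~\ref{l.admissible} there are admissible functions $w_0,\dots,w_m$ with $\sum_i w_i\ge a>0$, such that $w_0$ vanishes on $\bigcup_i A_i$ and $w_i$ is supported in $V_i$ for $i\geq1$. Write $B_i=B_{w_i}$.

An orbit segment of duration $n$ has diameter $O(n)$ in $\mt$, and $\Gamma$ grows at most exponentially. So there is $H$ such that, for each compact $Q\subset\mt$, the set $\phi_{[0,n]}(Q)$ meets $O(e^{Hn})$ translates of $Q$. Fix $K$ with $Ka>H$. We will take
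\[ w=Kw_0+\sum_{i\ge1}c_iw_i \]
for suitable constants $c_i>0$. On the leaves in $\overline{V_i}$, the cocycle $B_w$ equals $KB_0+c_iB_i$. So each $c_i$ can be chosen independently of the others.

\emph{Step 2: a Poincar\'e series.} Fix $i$ and a point $z\in\mt$ above $A_i$. Let $\Delta$ be a short arc in the stable leaf of $z$, transverse to the flow, with $z$ in its interior. Consider the sector $\Sigma=\phi_{(-\infty,0]}(\Delta)$. For $c>0$ put $B^c=KB_0+cB_i$ and
\[ \nu^c_\tau=\sum_{\gamma\in\Gamma}\ \sum_{x\in\tau\cap\gamma\Sigma}e^{-B^c(x,\gamma z)}\,\delta_x . \]
This family is $\Gamma$-invariant. A term with $x\in\gamma\phi_{-r}(\Delta)$ has weight $O(e^{-\min(K,c)ar})$. So the total mass on a compact transversal is finite for large $c$.

The mass is infinite for small $c>0$ if $\tau$ lies in an unstable leaf above $A_i$. Indeed, by expansivity, every transverse arc of a definite size in such a leaf has two disjoint subarcs that flow in bounded time onto arcs of that size. By minimality of $A_i$, each such arc has a point that flows into a translate of $\Delta$ in bounded time. So exponentially many points of $\tau$ reach a translate of $\Delta$ within time $n$. Their orbits stay above $A_i$, so for these terms $B_0$ is bounded and $B_i=O(n)$.

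Fix finitely many compact transversals, including one of this kind, whose interiors project to meet every leaf of $\cF^s$. Let $P(c)$ be their total mass. Its abscissa of convergence $c_i$ is finite and positive.

\emph{Step 3: the limit.} Let $h\colon\tau\to\tau'$ be a holonomy map between compact transversals. The terms for which both $x$ and $hx$ lie in $\gamma\Sigma$ satisfy \eqref{e.RN} exactly, with $B^c$ in place of $B_w$.

Suppose that only one of the two points lies in $\gamma\Sigma$. Then a leafwise path from $x$ to $hx$, which can be taken in a fixed compact set, crosses $\gamma\partial\Sigma$. The boundary $\partial\Sigma$ consists of $\Delta$ and two backward orbits. Each unit segment of these accounts for boundedly many $\gamma$, and the weights decay exponentially along them. So the unmatched terms have bounded total weight, uniformly for $c$ near $c_i$. In particular, every compact transversal has mass $O(P(c)+1)$.

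If $P(c_i)=\infty$, let $\mu^i$ be a weak limit of $\nu^c/P(c)$ as $c\downarrow c_i$. It is nonzero, is supported above $\overline{V_i}$, and satisfies \eqref{e.RN}.

If $P(c_i)<\infty$, first multiply each term by $k(B_i(x,\gamma z))$, where $k$ is Patterson's weight \cite{Pat}. This is a nondecreasing function with $k(\xi+1)/k(\xi)\to1$ which makes the series diverge at $c_i$ without changing its abscissa. The unmatched terms remain bounded. The extra factor in the matched terms tends to $1$ outside sets of bounded total weight. So the conclusion is the same.

\emph{Step 4: support and atoms.} The support of $\mu^i$ defines a closed $\cF^s$-saturated set $Z_i\subset\overline{V_i}$. Suppose that it misses $V_i$. Then it misses all the basins, so $w=Kw_0\ge Ka$ on $Z_i$.

Cover $M$ by finitely many foliation boxes, each with a reference transversal of finite mass. For a compact transversal $\tau$, the set $\phi_n(\tau)$ meets $O(e^{Hn})$ lifted boxes. By \eqref{e.RN}, the points of $\tau$ that land in any one of them have mass $O(e^{-Kan})$. Letting $n\to\infty$ gives $\mu^i=0$, a contradiction.

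So $Z_i$ meets $V_i$. Being closed and invariant, it meets $A_i$. By Lemma~\ref{l.dense}, $\mu=\sum_i\mu^i$ has full support.

Finally, an atom at $x$ would give atoms of mass tending to infinity on the reference transversals near $\phi_n(x)$, by \eqref{e.RN}. So $\mu$ has no atoms.
\end{proof}

\subsection{Proof of Theorem~\ref{thmC}}
Use $\mu_\tau$-length as a coordinate on each transversal. By \eqref{e.RN}, this defines a $\Gamma$-invariant $C^1$ structure on the stable leaf space. Measured in finitely many reference charts, holonomy along an orbit segment expands exponentially in its duration. Reversing time gives such a structure on the unstable leaf space, with exponential contraction. Their local product is a $\Gamma$-invariant $C^1$ structure on $\cO$.

It remains to treat the flow direction. Choose finitely many pairwise disjoint compact flow boxes $D_j\times[-\kappa,\kappa]$ whose interiors meet every orbit. Choose $C^1$ functions $\rho_j\ge0$, supported in the interior of $D_j$, such that every orbit meets one of the sets $\{\rho_j>0\}$. Let $v$ equal $\rho_j(z)\chi(\xi)$ on the $j$-th box and $0$ elsewhere.

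Let $q\colon\mt\to E$ collapse the orbit segments on which $v$ vanishes. Integration of $v$ makes $E$ a principal $\RR$-bundle over $\cO$, on which $\Gamma$ acts. The bottom faces of the lifted boxes give local sections of $E$. Since the boxes are disjoint, the difference of two such sections is locally a finite sum of functions $\rho_j$, with a sign. So $E$ is a $C^1$ bundle, and $\Gamma$ acts by $C^1$ automorphisms.

Choose $T$ such that $v$ has positive integral on every orbit segment of duration $T$. Averaging in the affine fibers of $E$, put
\[ \Psi(x)=\frac1T\int_0^Tq(\phi_rx)\,dr . \]
This map is continuous and equivariant, and it is an increasing bijection from each orbit to the corresponding fiber. So it is a homeomorphism, and an orbit equivalence between $\phi$ and the translation flow on the closed $C^1$ manifold $E/\Gamma$. The latter is a $C^1$ flow whose derivative transverse to the orbits is uniformly hyperbolic.

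Give $E/\Gamma$ a compatible smooth structure. It is then diffeomorphic to $M$, by uniqueness of smooth structures in dimension $3$. By Hart's theorem \cite{Har}, every $C^1$ flow is $C^1$-conjugate to the flow of a $C^1$ vector field. In our case this vector field is nonsingular with hyperbolic linear Poincar\'e flow, so it is Anosov \cite{Doe}. By structural stability, it is orbit equivalent to any $C^1$-close $C^\infty$ vector field. \qed

\section{Extensions and limits of the arguments}

\subsection{Beyond dynamical coherence}
Coherence cannot be dropped from Theorem~\ref{thmA}, since \cite{BM} produces double translations on hyperbolic manifolds. We do not classify the incoherent diffeomorphisms, which are the subject of the work announced in \cite{FP}. Theorem~\ref{thmC} does apply to them: it gives a smooth model for the flow underlying any collapsed Anosov flow.

\subsection{The examples}
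The diffeomorphisms of Theorem~\ref{thmB} have minimal center stable and center unstable foliations. Their center stable foliation, for instance, is defined by the map $p$, which conjugates the action on its leaf space to the minimal action of $\Gamma$ on $\RR$. So the double translation alternative of \cite[Theorem C]{BFFP1} persists under all iterates and finite covers. We do not know whether these examples can be made transitive or volume preserving.

\subsection{External inputs}
Two of the results we quote are taken from recent preprints. Theorem~\ref{t.FP} is used only for Theorem~\ref{thmA}, and the first assertion of Theorem~\ref{t.BM} only for Theorem~\ref{thmB}. Theorem~\ref{thmC} is independent of both.

\end{document}
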